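\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\newtheorem*{mainA}{Theorem~\ref{thm:main}}
\newtheorem*{KeyProp}{Proposition~\ref{prop:induction}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\DeclareMathOperator{\stab}{Stab}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hull}{hull}

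\begin{document}
\title{Cubulated Groups with Abelian Hierarchies are Virtually Special}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group has an abelian hierarchy if it can be built from virtually abelian groups and virtually compact special hyperbolic groups by repeated amalgams and HNN extensions over virtually abelian subgroups, all of these being finitely generated.
We prove that such a group is virtually special if and only if it acts properly on a CAT(0) cube complex that is either locally finite or finite dimensional.
These conditions are also equivalent to being virtually RFRS, and to every cyclic subgroup being a virtual retract.
No cocompactness, malnormality or relative hyperbolicity is assumed.
\end{abstract}

\maketitle

\section{Introduction}

A group has \emph{depth $0$} if it is finitely generated and virtually abelian, or if it is hyperbolic and virtually compact special.
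It has \emph{depth at most $n+1$} if it splits as a finite graph of groups whose vertex groups have depth at most $n$ and whose edge groups are finitely generated and virtually abelian.
A group of finite depth is said to have an \emph{abelian hierarchy}.
Examples include tubular groups, graphs of free groups with cyclic edge groups, graph manifold groups, limit groups and, up to finite index, mapping tori of polynomially growing automorphisms of free groups.
We call a group \emph{virtually special} if it has a finite index subgroup that embeds in a finitely generated right angled Artin group, following the work of Haglund and Wise~\cite{HW08}.

For hyperbolic groups, virtual specialness follows from a quasiconvex hierarchy by Wise~\cite{Wise21}, and from a geometric action on a CAT(0) cube complex by Agol~\cite{Agol13}.
Huang and Wise~\cite{HuangWise} and Li~\cite{Li} gave criteria for certain non-hyperbolic compact graphs of cube complexes.
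Groups with abelian hierarchies often have no cocompact cubulation, and they have been treated one family at a time.
Hsu and Wise cubulated balanced graphs of free groups with cyclic edge groups~\cite{HsuWise}.
Liu~\cite{Liu} and Przytycki and Wise~\cite{PW} determined which graph manifold groups are virtually special.
Wise characterised the tubular groups that act freely on a CAT(0) cube complex~\cite{Wise14}, and Woodhouse showed that the virtually special ones are exactly those for which the complex can be taken locally finite~\cite{Woodhouse18}.
Wu and Ye treated CAT(0) free-by-cyclic tubular groups with one vertex group~\cite{WuYe}.
Merladet Urig\"uen, Minasyan, Wu and Ye deduced from Woodhouse's work that a tubular group is virtually special when it has property \emph{(VRC)}, meaning that each cyclic subgroup is a retract of a finite index subgroup~\cite{MM}.
Our main result covers all abelian hierarchies.
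An action on a cube complex is called \emph{proper} if its vertex stabilizers are finite.

\begin{mainA}
Suppose that $G$ has a finite index subgroup with an abelian hierarchy. The following are equivalent:
\begin{enumerate}
\item $G$ is virtually special.
\item $G$ acts properly on a locally finite CAT(0) cube complex.
\item $G$ acts properly on a finite dimensional CAT(0) cube complex.
\item $G$ is virtually RFRS.
\item $G$ has (VRC).
\end{enumerate}
\end{mainA}

In particular, if the fundamental group of a finite dimensional nonpositively curved cube complex has an abelian hierarchy, then it is linear over $\ZZ$ and residually finite.
If the hierarchy has cyclic edge groups and ends in trivial groups, then the group is also virtually free-by-$\ZZ$, by~\cite{HagenWise}.

The hypotheses are needed in the following senses.
Gersten's tubular group~\cite{Gersten} acts freely on a CAT(0) cube complex but is not virtually special~\cite{Wise14,Button}, so some finiteness condition on the complex is required.
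The simple groups of Burger and Mozes~\cite{BM} show that free edge groups cannot be allowed.
Finally, we give an example showing that (3) does not imply (1) if $F_2\times F_2$ is admitted at depth $0$, even when all edge groups are cyclic.
An induction on depth must therefore remember more about a vertex group than its virtual specialness.

\subsection{Structure of the Paper}

Section~\ref{sec:background} introduces \emph{systems}, which are group actions on disjoint unions of lines, and what it means for one system to \emph{approximate} another on a finite set of group elements.
Systems take the place of the equitable sets of~\cite{Wise14}.
Those with finitely many lines correspond to the virtually abelian quotients used in~\cite{MM}.
In Section~\ref{sec:cubes} we extract a system from an action on a cube complex.

In Section~\ref{sec:axial} we approximate axes in trees by finite systems.
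This is a form of the omnipotence of~\cite{Wise00,Shepherd23} in which every elevation is controlled.
In Section~\ref{sec:raag} we attach a system $L(\bZ)$ to each \emph{Artin action} $\bZ$, which is a virtual homomorphism to a right angled Artin group.
We also show how to re-embed a right angled Artin group so that the axes of prescribed elements all have the same shape.
This lets us glue Artin actions along abelian subgroups in Section~\ref{sec:gluing}.

Section~\ref{sec:induction} proves the following statement by induction on depth, deduces Theorem~\ref{thm:main}, and gives the example mentioned above.

\begin{KeyProp}
Let $G$ have (VRC) and let $K\leqslant G$ have an abelian hierarchy.
\begin{enumerate}
\item[(a)] Every tame $K$-system is approximable.
\item[(b)] For each finite $\cS\subseteq K$ there is a faithful Artin action $\bZ$ of $K$ such that $L(\bZ)$ approximates a finite $G$-system on $\cS$.
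\end{enumerate}
\end{KeyProp}

\section{Background, Systems and Approximations}\label{sec:background}

Groups denoted $G$, $H$ or $K$ are finitely generated, and actions on trees are without inversions.

\subsection{Virtual Retractions}

We use the following facts from~\cite{Minasyan} and~\cite[Cor 1.3]{MM}.
A group $G$ has (VRC) if and only if for each $g\in G$ some homomorphism to a finitely generated virtually abelian group is injective on $\langle g\rangle$.
In that case each finitely generated virtually abelian subgroup of $G$ also injects in such a quotient, and is separable in $G$.
Property (VRC) passes to subgroups and to finite index overgroups, and virtually special groups have it.
A virtually polycyclic group with (VRC) is virtually abelian.

\subsection{Systems}

A \emph{line} is a metric space isometric to $\QQ$.
An \emph{$H$-system} is a disjoint union $L$ of lines with an action of $H$ that maps lines isometrically to lines.
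Maps between systems are always isometries on each line.
A system is \emph{finite} if it has finitely many lines, in which case $H$ acts through a virtually abelian group.
Systems can be restricted to subgroups, induced from subgroups, multiplied by finite $H$-sets, and rescaled by positive rationals.

An element $g$ is \emph{active} on a line if some positive power of $g$ preserves that line and translates it nontrivially.
Let $L_g$ be the union of the lines on which $g$ is active, and for $\cS\subseteq H$ let $L_\cS=\bigcup_{s\in\cS}L_s$.
Then $L_{g^n}=L_g$ for $n\neq0$, and $L_{hgh^{-1}}=hL_g$.
The system is \emph{tame} if each $L_g$ has finitely many lines.

Let $C\leqslant H$ be finitely generated and virtually abelian.
A finite generating set of $C$ is \emph{adapted} if it includes generators $c_1,\dots,c_r$ of a finite index abelian subgroup $C_0$.
If $L$ is tame then $L_C=L_{c_1}\cup\dots\cup L_{c_r}$, so $L_C$ is a finite $C$-system.
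Indeed, for $c\in C_0$ a finite index subgroup of $C_0$ acts on each line of $L_c$ by translations, and this action is nontrivial on a power of some $c_i$.

\begin{defn}
Let $\cS\subseteq H$ be finite. A system $M$ \emph{approximates} $L$ \emph{on $\cS$}, with \emph{degree} $N\geq1$, if there is a map $\lambda:M_\cS\to L$ such that:
\begin{enumerate}
\item $\lambda(hx)=h\lambda(x)$ whenever $h\in\cS$ and $x,hx\in M_\cS$.
\item For each $s\in\cS$, each line of $L_s$ is the image of exactly $N$ lines of $M_s$.
\end{enumerate}
A system is \emph{approximable} if on each finite set it is approximated by some finite system.
\end{defn}

Condition (1) implies $\lambda(M_s)\subseteq L_s$.
The following properties are immediate and will be used without comment.
Approximations compose, and their degrees multiply.
An equivariant map $M\to L$ with $N$ lines over each line is an approximation on every set; an example is the projection $X\times L\to L$ for a nonempty finite $H$-set $X$.
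Finitely many approximations can be given the same degree by taking disjoint copies, and a disjoint union of approximations of equal degree is an approximation.
If $M$ and $L$ are tame and $\cS$ contains an adapted generating set of $C$, then $\lambda:M_C\to L_C$ is $C$-equivariant and $N$-to-one.

\begin{lem}\label{lem:induce}
Let $H'\leqslant H$ have finite index and let $\cS\subseteq H$ be finite.
There is a finite $\cS'\subseteq H'$ such that, if an $H'$-system $M$ approximates $L$ on $\cS'$, then $H\times_{H'}M$ approximates $H\times_{H'}L$ on $\cS$.
\end{lem}

\begin{proof}
Choose coset representatives $a_i$, and $m\geq1$ such that $H'$ contains all $m$th powers.
Let $\cS'$ consist of the elements $a_i^{-1}s^ma_i$ and those $a_j^{-1}sa_i$ that lie in $H'$, for $s\in\cS$.
The required map is $a_ix\mapsto a_i\lambda(x)$.
\end{proof}

Note that if $L$ is already an $H$-system then $H\times_{H'}L=H/H'\times L$, which approximates $L$.

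\begin{lem}\label{lem:match}
Let $\lambda_i:M_i\to L$, for $i=1,2$, be equivariant $N$-to-one maps of finite $C$-systems.
Suppose that a normal subgroup $C'$ is the stabilizer of every line of $M_1$ and of $M_2$.
Then there is an isomorphism of $C$-systems $\varphi:M_1\to M_2$ with $\lambda_2\varphi=\lambda_1$.
\end{lem}

\begin{proof}
The lines of $M_i$ over a line $\ell$ form a free $\stab(\ell)/C'$-set with $N$ elements.
Choose an isomorphism between these two sets for one $\ell$ in each orbit, extend equivariantly, and use $\lambda_2^{-1}\lambda_1$ on each line.
\end{proof}

\begin{lem}\label{lem:vrc}
Let $K$ split as a finite graph of groups whose vertex groups $K_v$ are finitely generated with (VRC), and whose edge groups $K_e$ are finitely generated and virtually abelian.
Let $L$ be a tame $K$-system whose restriction to each vertex group is approximable.
\begin{enumerate}
\item Suppose that $L_g\neq\emptyset$ for each infinite order element $g$ of an edge group.
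Then, given finite index subgroups $K_v^0\leqslant K_v$, there is a finite index normal subgroup $K'\leqslant K$ with $K'\cap K_v\leqslant K_v^0$ for all $v$.
\item Suppose that $L_g\neq\emptyset$ for each infinite order element $g$ of a vertex group. Then $K$ has (VRC).
\end{enumerate}
\end{lem}

\begin{proof}
Choose finite $K_v$-systems $\Omega_v$ that approximate $L$, with a common degree, on adapted generating sets of the incident edge groups.
Shrink $K_v^0$ so that it is normal in $K_v$, acts on each line of $\Omega_v$ by translations, and meets the incident edge groups in torsion-free subgroups.
For $n\geq1$ let $K_v^n$ consist of the elements of $K_v^0$ whose translation numbers all lie in $n\ZZ$.
This is a finite index normal subgroup of $K_v$.

Let $e$ join $v$ to $w$.
An element of $K_v^0\cap K_e$ is determined by its translation numbers on $L_{K_e}$, and it lies in $K_v^n$ exactly when these are in $n\ZZ$.
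When $n$ is sufficiently divisible, $K^n_v\cap K_e$ is therefore contained in the finite index subgroup $K_v^0\cap K_w^0\cap K_e$.
By symmetry $K_v^n\cap K_e=K_w^n\cap K_e$.
Thus $K$ maps to the fundamental group of a graph of finite groups $K_v/K_v^n$.
That group is virtually free, and the preimage of a free normal subgroup of finite index proves~(1).

For (2) let $g\in K$.
Vertex groups are residually finite and edge groups are separable in them.
So if $g$ has finite order, or is hyperbolic in the Bass-Serre tree, we can choose the $K_v^0$ so that $\langle g\rangle$ injects in the virtually free quotient, which has (VRC).
Otherwise we may assume that $g$ has infinite order and lies in a vertex group $K_u$, and we choose $\Omega_u$ to approximate $L$ on $g$ as well.
Add lines with trivial action so that all the $\Omega_v$ have the same number of lines, and multiply each by $K/K'$, with $K'$ as in~(1).

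Now $\Omega_v$ and $\Omega_w$ are isomorphic as $K_e$-systems.
Their parts on which $K_e$ is active are isomorphic by Lemma~\ref{lem:match}.
The remaining parts have equally many lines, each with stabilizer $K'\cap K_e$ acting trivially.
These isomorphisms assemble the $\Omega_v$ into a single finite $K$-system, on which $g$ acts with infinite order.
\end{proof}

If $K$ itself has (VRC), then (1) applies with a suitable finite system $L$.

\section{Systems From Cube Complexes}\label{sec:cubes}

The lines in the next result are close relatives of the $0$-simplices of Hagen's simplicial boundary~\cite{Hagen}, and their translation numbers are transfer characters as in~\cite{Cornulier}.

\begin{prop}\label{prop:cubes}
Let $G$ act properly on a CAT(0) cube complex that is locally finite or finite dimensional.
Then there is a tame $G$-system $L$ with $L_g\neq\emptyset$ for every $g$ of infinite order.
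\end{prop}

\begin{proof}
After a cubical subdivision, each element of infinite order translates a combinatorial geodesic~\cite{Haglund}.
Fix a vertex $y$.
A \emph{chain} is a sequence $(g^n\fh)_{n\geq0}$, where $\fh$ is a halfspace and $g\fh\subsetneq\fh$.
Only finitely many hyperplanes separate two vertices, so $g^ny\in\fh$ and $g^{-n}y\notin\fh$ for large $n$.
Two chains are \emph{equivalent} if each term of either contains a term of the other, and a \emph{direction} is an equivalence class of chains.

Given a chain, let $U$ be the set of halfspaces $\fk$ with $g^n\fh\subseteq\fk\subseteq\fh$ for some $n$.
Then $g^mU$ consists of the members of $U$ contained in $g^m\fh$.
Each $\fk\in U$ separates two points of $\langle g\rangle y$, so $U$ meets only finitely many $\langle g\rangle$-orbits.
For each such $\fk$, the set of $j$ with $g^j\fk\in U$ is bounded below and closed under adding $1$.
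Hence $U-gU$ is finite, and it contains $\fh$.
It follows that each term of the chain contains all but finitely many members of $U$, and that equivalent chains give sets $U$ with finite symmetric difference.
So each direction $\xi$ has a homomorphism
\[
\chi_\xi:\stab(\xi)\to\ZZ,\qquad \chi_\xi(f)=|U-fU|-|fU-U|,
\]
which does not depend on the chain, and $\chi_\xi(g)>0$.
Let $L$ be the disjoint union, over orbit representatives $\xi$, of the systems $G\times_{\stab(\xi)}\QQ$, where $\stab(\xi)$ translates $\QQ$ through $\chi_\xi$.
The lines of $L$ correspond to the directions.

To see that $L$ is tame, suppose that $h$ is active on the line of $\xi$.
Then some $f=h^r$ with $r\in\ZZ$ has $\chi_\xi(f)>0$.
Computing $\chi_\xi(f)$ one $\langle f\rangle$-orbit at a time, we find $\fk$ such that the halfspaces $f^j\fk$, for $j\geq0$, are distinct members of $U$.
Each of them contains a term of the chain, and each term contains all but finitely many of them.
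So for all large $m$ the sequence $(f^{mn}\fk)_n$ is a chain representing $\xi$.
Thus $\xi$ is determined by $\fk$ and the sign of $r$.
Since $\fk$ separates two points of $\langle h\rangle y$, these directions $\xi$ fall into finitely many $\langle h\rangle$-orbits, and each orbit is finite because $h$ is active.

Finally let $g$ have infinite order.
Let $\fh_i$, for $i\in\ZZ$, be the successive halfspaces entered by an axis of $g$; they form finitely many $\langle g\rangle$-orbits.
It suffices to find two nested ones in the same orbit.
If the complex is finite dimensional, they exist because the hyperplanes in an orbit cannot pairwise cross.
If it is locally finite, then for large $j$ the hyperplane of $\fh_j$ is not adjacent to a fixed vertex of the axis.
Another hyperplane then separates the two, so $\fh_j\subsetneq\fh_i$ for some $i$.
By periodicity the same holds for every $j$.
This gives an infinite ascending sequence of halfspaces $\fh_j$, and two of its terms lie in one orbit.
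\end{proof}

\section{Axial Systems}\label{sec:axial}

In this section $H$ acts cocompactly on a tree $T$.
An \emph{axis} is the axis $\alpha$ of a hyperbolic element, and $H_\alpha$ is its stabilizer.
A finite $H_\alpha$-system $F$ is \emph{axial} if the hyperbolic elements of $H_\alpha$ are active on all of its lines and the elliptic elements are active on none.
A finite index subgroup of $H_\alpha$ then translates each line by a nonzero rational multiple of its signed translation length along $\alpha$.
We call this multiple, defined up to sign, the \emph{slope} of the line.
An \emph{axial $H$-system} is a finite disjoint union of systems $H\times_{H_\alpha}F$ with $F$ axial.

For a finite index normal subgroup $H_1\leqslant H$, let $T(H_1)$ be the universal cover of the finite graph $H_1\backslash T$.
It is the quotient of $T$ by the subgroup $J$ generated by the elliptic elements of $H_1$.
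The virtually free group $H/J$ acts on it properly and cocompactly, and $H_1/J$ acts freely.
We denote images in $T(H_1)$ by bars.
If edge stabilizers are separable, then any given finite subtrees and axes, finitely many in number, embed in $T(H_1)$ once $H_1$ is small enough.
For an axis this holds because it has finitely many orbits of pairs of adjacent edges.

\begin{lem}\label{lem:tree}
Suppose that edge stabilizers are separable.
Let $F$ be an axial $H_\alpha$-system such that some finite index subgroup of $H$ meets $H_\alpha$ in a group acting on each line of $F$ by translations.
Let $\cY$ be a union of finitely many orbits of subtrees with cocompact stabilizers.
Assume:
\begin{enumerate}
\item[$(\dagger)$] For some $H_1$ there are edges $e,e'$ of $\alpha$ such that no $Y\in\cY$ has $\bar e,\bar e'\subseteq\bar Y$ in $T(H_1)$.
\end{enumerate}
Let $\cS$ be a finite set whose hyperbolic elements have their axes in $H\alpha\cup\cY$.
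Then $H\times_{H_\alpha}F$ is approximated on $\cS$ by a finite system on which no element stabilizing a member of $\cY$ is active.
\end{lem}

\begin{proof}
We may assume that $F$ is a single orbit of lines, of slope $c$.
Let $\alpha_1,\dots,\alpha_k$ be the distinct axes $h\beta$, where $h\in\cS\cup\{1\}$ and $\beta\in H\alpha$ is the axis of an element of $\cS$.
Condition $(\dagger)$ persists when $H_1$ shrinks.
So we may assume that $H_1\cap H_\alpha$ acts on each line of $F$ by translations, that $\alpha$ embeds in $T(H_1)$, and that the $\bar\alpha_i$ are distinct.

Let $\mathcal F$ be the family of images of members of $H\alpha\cup\cY$.
Only finitely many members of $\mathcal F$ contain $\bar e$, and distinct translates of $\bar\alpha$ have bounded intersection.
After moving $e'$ along $\alpha$ away from $e$, we may assume that $\bar\alpha$ is the only member of $\mathcal F$ containing both $\bar e$ and $\bar e'$.

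Put $\pi=H_1/J$.
For $W\in\mathcal F$ and an edge $f$, the set of $g\in\pi$ with $gf\subseteq W$ is a finite union of cosets of the finitely generated group $\stab_\pi(W)$.
Such subgroups are separable~\cite{Hall}.
So there is a finite index subgroup $\pi_2\leqslant\pi$, normal in $H/J$, with the following properties:
\begin{itemize}
\item $\bar e$ and $\bar e'$ have distinct images in $\pi_2\backslash T(H_1)$, and the closed path $\stab_{\pi_2}(\bar\alpha)\backslash\bar\alpha$ traverses each of these images exactly once.
\item A member of $\mathcal F$ whose image contains both edges lies in $\pi_2\bar\alpha$.
\item The $\bar\alpha_i$ lie in distinct $\pi_2$-orbits.
\end{itemize}
Let $m$ be the length of this closed path.
Label the two edges by the reflections $x\mapsto-x$ and $x\mapsto cm-x$ of $\QQ$, and label all other edges by the identity.
Multiplying labels along loops gives an action of $\pi_2$ on $\QQ$.
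Let $H_2\leqslant H$ be the preimage of $\pi_2$ and put $\Omega=H\times_{H_2}\QQ$.

A loop that misses one of the two edges acts on $\QQ$ with finite order.
So elliptic elements, and elements stabilizing members of $\cY$, are nowhere active on $\Omega$.
An element with axis $\beta\in H\alpha$ is active exactly on the union $\Omega_\beta$ of the lines $a\QQ$ with $a^{-1}\bar\beta\in\pi_2\bar\alpha$.
The sets $\Omega_{\alpha_i}$ are pairwise disjoint.
Each line of $\Omega_\alpha$ has slope $c$, and its stabilizer in $H_\alpha$ is $H_2\cap H_\alpha$, which acts on it by translations.
So there is an $H_\alpha$-equivariant map $\Omega_\alpha\to F$, necessarily of constant degree.
Its translates $\Omega_{g\alpha}\to gF$, for $g\alpha\in\{\alpha_1,\dots,\alpha_k\}$, together form the required approximation.
\end{proof}

\begin{cor}\label{cor:tree}
Every axial $H$-system is approximable, provided that:
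\begin{enumerate}
\item products of two edge stabilizers are separable;
\item finite index subgroups of stabilizers of axes are separable;
\item for axes $\alpha,\beta$ in different orbits, the segments $\alpha\cap g\beta$ have length bounded independently of $g\in H$.
\end{enumerate}
\end{cor}

\begin{proof}
Given $\alpha$ and $\cS$, let $\cY$ consist of the translates of those axes $\beta\notin H\alpha$ that belong to elements of $\cS$.
We need only check $(\dagger)$.
By (3) choose $e,e'\subseteq\alpha$ that lie in no common member of $\cY$.
Take $H_1$ so small that $\alpha$ and the members of $\cY$ embed in $T(H_1)$.
If $(\dagger)$ fails, then some member of $\cY$ contains edges of $H_1e$ and $H_1e'$ at the same distance apart as $e$ and $e'$.
Pairs of edges of $He$ and $He'$ at that distance in members of $\cY$ fall into finitely many orbits.
Choose representatives $(ae,be')$; then $a^{-1}b\notin H_eH_{e'}$ by the choice of $e,e'$.
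The failure of $(\dagger)$ gives $a^{-1}b\in H_1H_eH_{e'}$ for one of them.
By (1) this is impossible for small $H_1$.
\end{proof}

\section{Right Angled Artin Groups}\label{sec:raag}

Let $A=A(\Gamma)$ be the right angled Artin group on a finite graph $\Gamma$, and let $Z=Z(\Gamma)$ be the universal cover of its Salvetti complex.
Edges and hyperplanes of $Z$ are labelled by vertices of $\Gamma$.
A \emph{standard subcomplex} is a translate of $Z(\Lambda)$ for an induced subgraph $\Lambda\subseteq\Gamma$.
A subgroup is \emph{convex-cocompact} if it acts cocompactly on a convex subcomplex.
We need the following theorem for at most three factors.

\begin{thm}[{Shepherd \cite{Shepherd23}, \cite[Thm 1.1]{Shepherd24}}]\label{thm:shepherd}
A product of finitely many convex-cocompact subgroups of $A$ is separable.
\end{thm}

\subsection{Pure Elements}

The \emph{support} of an element is the set of letters in a cyclically reduced conjugate.
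A nontrivial element is \emph{pure} if it is not a proper power and its support does not split as a join.
We recall the following from~\cite{Servatius}.
Each $g\in A$ is a product of nonzero powers of commuting pure elements that generate distinct cyclic subgroups.
These \emph{pure factors} are unique up to inversion, and an element commutes with $g$ if and only if it commutes with each of them.
Commuting pure elements generating distinct subgroups have disjoint supports that span a join.
If $p$ is pure and cyclically reduced, then the normalizer of $\langle p\rangle$ is $\langle p\rangle\times A(\lk p)$, where $\lk p$ consists of the letters adjacent to every letter of $\supp p$.
In particular, the pure factors of the elements of a virtually abelian subgroup generate a finitely generated abelian group, which contains all roots of its elements.

For each conjugacy class of pure cyclic subgroups, choose a cyclically reduced word $p$ generating a representative.
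Let $\gamma_p$ be the geodesic through $1$ reading $\cdots ppp\cdots$.
Let $\langle p\rangle\times A(\lk p)$ act on the rational points of $\gamma_p$ through its first factor, and induce this action to $A$.
The disjoint union of the resulting systems is denoted $L(A)$.
Its lines correspond to the pure cyclic subgroups.
An element is active exactly on the lines of its pure factors, so $L(A)$ is tame.
Since $A(\lk p)$ preserves each hyperplane crossing $\gamma_p$, each line comes with vertices, and with a sequence $(h_i)_{i\in\ZZ}$ of \emph{hyperplanes of the line} corresponding to its edges.

A \emph{flat} is a translate of $\gamma_{p_1}\times\dots\times\gamma_{p_k}\subseteq Z$, where $k\geq0$ and $p_1,\dots,p_k$ are distinct commuting chosen words.
It is canonically identified with the product of $k$ lines (completed to real lines), which are said to \emph{span} it.
Commuting pure elements can be simultaneously conjugated to the chosen words or their inverses.
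So their lines span a flat, and they preserve it.

For the rest of this section $\cP\subseteq L(A)$ is a union of finitely many orbits of lines.

\begin{lem}\label{lem:overlap}
The group $\langle p\rangle$ acts cocompactly on $\hull(\gamma_p)$.
There is $R\geq1$ such that, if $h_i,h_j$ are hyperplanes of a line of $\cP$ and $|i-j|>R$, then they are disjoint and do not both belong to any other line of $\cP$.
\end{lem}

\begin{proof}
The non-commutation graph on $\supp p$ is connected.
So when $j-i$ is large, $h_i$ and $h_j$ are joined by a sequence of hyperplanes along $\gamma_p$ in which consecutive terms have non-adjacent labels.
Hence they are disjoint, and $Q=\hull(\gamma_p)$ lies in a bounded neighbourhood of $\gamma_p$.

Let $Q'$ be the hull of a geodesic of another line of $\cP$, and suppose that it crosses $h_i$ and $h_j$ with $j-i$ large.
Then $Q$ and $Q'$ both cross all hyperplanes separating $h_i$ from $h_j$, and every letter of $\supp p$ labels one of these.
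A hyperplane separating $Q$ from $Q'$ therefore has its label in $\lk p$.
After translating $Q'$ by an element of $A(\lk p)$, we may assume that it meets $Q$.
Up to $\langle p\rangle$ this leaves finitely many possibilities for $Q'$.
For each of them $Q\cap Q'$ is compact, since distinct pure cyclic subgroups intersect trivially.
Every hyperplane crossing both $Q$ and $Q'$ crosses $Q\cap Q'$, so $j-i$ is bounded.
\end{proof}

\begin{lem}\label{lem:raagapprox}
Let $\cO\subseteq\cP$ be the orbit of the line of $p$, and let $\cS$ be a finite set with $L(A)_\cS\subseteq\cP$.
Then $\cO$ is approximated on $\cS$ by a finite system $\Omega_\cO$ on which $\stab(h)$ acts through a finite group for every hyperplane $h$ with label in $\supp p$.
Consequently every $A$-invariant union of lines of $L(A)$ is approximable.
\end{lem}

\begin{proof}
Choose $x\in\supp p$ and let $T_x$ be the tree dual to the hyperplanes labelled $x$.
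An element has at most one pure factor involving $x$.
If it has one, then the two have the same axis in $T_x$, and otherwise the element is elliptic.
Let $\alpha$ be the axis of $p$.
By Lemma~\ref{lem:overlap} its stabilizer is $\langle p\rangle\times A(\lk p)$, so $\cO$ is an axial system.

Let $\mathcal W$ consist of the translates of $\hull(\gamma_q)$, for the chosen words $q$ of $\cP-\cO$, together with the carriers of hyperplanes with labels in $\supp p$.
Let $\cY$ consist of their images in $T_x$.
Choose edges $e,e'$ far apart on $\alpha$, and regard them as hyperplanes.
No member of $\mathcal W$ crosses both.
For hulls this is Lemma~\ref{lem:overlap}.
For carriers it holds because $e$ and $e'$ are separated by many hyperplanes with each label in $\supp p$, and hyperplanes with equal labels do not cross.

The set of $g\in A$ such that some member of $\mathcal W$ crosses both $e$ and $ge'$ is a finite union of sets $\stab(e)\,a\stab(W)\,b\stab(e')$.
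It does not contain $1$, so by Theorem~\ref{thm:shepherd} it misses a finite index normal subgroup.
This proves $(\dagger)$, and Lemma~\ref{lem:tree} provides $\Omega_\cO$.
The finitely generated group $\stab(h)$ acts on $\Omega_\cO$ through a virtually abelian torsion group, which is finite.
For the last statement, choose $\cP$ to contain $L(A)_\cS$ and treat its orbits one at a time.
\end{proof}

\begin{cor}\label{cor:axial}
Let $K$ be virtually special, and let it act cocompactly on a tree with finitely generated virtually abelian edge stabilizers.
Then every axial $K$-system is approximable.
\end{cor}

\begin{proof}
We check the hypotheses of Corollary~\ref{cor:tree}.
Let $K'$ be a finite index normal subgroup of $K$ that lies in a right angled Artin group $A$.

For (1) it suffices to show that $CC'$ is separable in $A$ when $C,C'\leqslant A$ are abelian.
Let $B\supseteq C$ and $B'\supseteq C'$ be generated by the pure factors of their elements.
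These act cocompactly on hulls of flats, so by Theorem~\ref{thm:shepherd} an element in the profinite closure of $CC'$ has the form $bb'$ with $b\in B$ and $b'\in B'$.
Approximate $L(A)$ by a finite system on the pure generators of $B$ and $B'$, and let $\phi$ be the resulting homomorphism to a virtually abelian group.
Different pure generators are active on disjoint nonempty sets of lines.
So an element of $B$ and an element of $B'$ with the same image under $\phi$ are equal.
Double cosets in finitely generated virtually abelian groups are separable, so $\phi(bb')=\phi(cc')$ for some $c\in C$ and $c'\in C'$.
Then $c^{-1}b=c'b'^{-1}$, and $bb'\in CC'$.

Stabilizers of axes are virtually polycyclic, hence virtually abelian, so (VRC) gives~(2).

For (3), note first that there is $k\geq1$ such that, whenever a positive power of $c\in K'$ fixes an edge $e$, so does $c^k$.
Indeed, the roots of elements of $K'\cap K_e$ lie in a finitely generated abelian group, and there are finitely many orbits of edges.
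Let $I_m\subseteq\alpha$ be the segment of radius $m$ about a fixed edge.
The pointwise stabilizers of the $I_m$ form a descending sequence whose rank is constant from some $m_0$ on.
All of them contain the $k$th powers of the elements of $K'$ fixing $I_{m_0}$.
So the sequence is eventually constant.

Suppose that translates of $\beta$ contain arbitrarily long segments of $\alpha$.
By the periodicity of $\alpha$ and $\beta$, there is an oriented edge of $\beta$ whose radius $m$ segment is carried to the oriented segment $I_m$ by an element of $K$, for every $m$.
The sets of such elements are nested cosets of the above stabilizers.
They therefore have a common element, and it carries $\beta$ to $\alpha$.
\end{proof}

\subsection{Standardizing Lines}

The convex hulls of different lines have different shapes, and need not admit a reflection.
We remove these differences by making nearby hyperplanes of each line cross.
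Let $\Delta(n,R)$ be the graph on $\ZZ/n$ in which distinct vertices are adjacent when their cyclic distance is at most $R$.
It is not a join when $n>2R+2$.

\begin{prop}\label{prop:standard}
There are integers $R$ and $n>2R+2$, a finite index normal subgroup $A'\leqslant A$, a homomorphism $A'\to A(\Gamma')$, and an equivariant isometric embedding $\sigma$ of the $1$-skeleton of $Z$ into that of $Z(\Gamma')$ taking squares to squares, such that:
\begin{enumerate}
\item The geodesics of the lines of $\cP$ are mapped to paths reading periodic words with period $x_1^{\pm1}\cdots x_n^{\pm1}$, where $i\mapsto x_i$ is an isomorphism from $\Delta(n,R)$ onto an induced subgraph of $\Gamma'$ (depending on the line).
\item Let $P$ be a flat spanned by lines of $\cP$, and let $Y(P)$ be the smallest standard subcomplex containing $\sigma(P)$.
If $k$ is a hyperplane of $Z$ and $\sigma(k)$ crosses $Y(P)$, then $k$ crosses $P$.
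\end{enumerate}
\end{prop}

Here $\sigma(k)$ is the hyperplane dual to the images of the edges dual to $k$.
Since $\sigma$ is isometric, it is injective on hyperplanes.

\begin{proof}
Take $R$ from Lemma~\ref{lem:overlap}.
Two distinct hyperplanes are \emph{near} if they cross, or if they are hyperplanes $h_i,h_j$ of a line of $\cP$ with $|i-j|\leq R$.
By the choice of $R$, hyperplanes $h_i,h_j$ of a line of $\cP$ are near exactly when $0<|i-j|\leq R$.
Near hyperplanes are separated by fewer than $R$ hyperplanes.

Put $d=2R\dim Z$.
A hyperplane $k$ is \emph{close} to a hyperplane or convex subcomplex $U$ if at most $d$ hyperplanes separate them.
Among more than $d$ separating hyperplanes there are $2R+1$ pairwise disjoint ones, by Dilworth's theorem.
Taking the middle one shows:
\begin{enumerate}
\item[$(*)$] If $k$ is not close to $U$, then some hyperplane separating them is not near $k$, and is not near $U$ either when $U$ is a hyperplane.
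\end{enumerate}

Apply Lemma~\ref{lem:raagapprox} to each orbit $\cO\subseteq\cP$, with $\cS$ the set of chosen words of $\cP$, and let $\Omega=\bigsqcup\Omega_\cO$.
Let $A_0$ be the subgroup of $A$ acting on every line of $\Omega$ by translations.
Let $A[n]\leqslant A_0$ consist of the elements whose translation numbers lie in $n\ZZ$.
Both are normal of finite index in $A$.
For $p\in\cS$, the translation numbers of $p^t\in A_0$ are $\pm t|p|$ on the nonempty set $\Omega_p$, and $0$ elsewhere.

\begin{claim}
There is a constant $r\geq d$, independent of $n$, with the following property.
If $h_i,h_j$ are hyperplanes of a line of $\cP$ and some $A[n]$-translate of $h_j$ is close to $h_i$, then $j-i$ is within $r$ of a multiple of $n$.
\end{claim}

To see this, assume that the line is that of $p\in\cS$, in the orbit $\cO$, and that $0\leq i<|p|$.
Write $h_j=p^th_{j_0}$ with $0\leq j_0<|p|$.
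The hyperplanes close to $h_i$ form finitely many $\stab(h_i)$-orbits.
So $ap^t\in\stab(h_i)\,g\stab(h_{j_0})$ for some $a\in A[n]$ and some $g$ in a fixed finite set.
Fix $m\geq1$ with $p^m\in A_0$, and write $t=qm+t_0$ with $0\leq t_0<m$.
Both stabilizers act on $\Omega_\cO$ through finite groups, so $ap^{qm}$ acts on it in one of finitely many ways.
It translates a line of $\Omega_p$ by $\pm qm|p|$ plus a multiple of $n$, and the claim follows.

Next choose a finite index normal subgroup $A_1$ of $A$, contained in $A_0$, such that:
\begin{enumerate}
\item[(i)] If two hyperplanes in one $A_1$-orbit are each separated from a hyperplane $h$ by at most $r$ hyperplanes, then they lie in one $\stab(h)$-orbit.
\item[(ii)] If $P$ is a flat spanned by lines of $\cP$, and $k$ is close to $\hull(P)$ and has an $A_1$-translate crossing $P$, then $k$ crosses $P$.
\end{enumerate}
There are finitely many orbits of hyperplanes $h$ and of flats $P$, and the group $B$ generated by the pure elements of $P$ acts cocompactly on $\hull(P)$.
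So these conditions ask us to separate finitely many elements from sets $\stab(h)\stab(k)$ and $B\stab(k)$, which Theorem~\ref{thm:shepherd} allows.
Put $A'=A_1\cap A[n]$, where $n>2R+2$ is divisible by $|p|\,[A:A_1]$ for all $p\in\cS$.
Then $p^t\in A'$ if and only if $n$ divides $t|p|$.

The vertices of $\Gamma'$ are the $A'$-orbits $[h]$ of hyperplanes, and two are adjacent when they have near representatives.
By (i):
\begin{enumerate}
\item[$(**)$] Suppose that $k\neq h$ and at most $r$ hyperplanes separate them. Then $[k]\neq[h]$, and $[k]$ is adjacent to $[h]$ if and only if $k$ is near $h$.
\end{enumerate}
Label each edge of $Z$ by the orbit of its hyperplane, keeping its orientation.
Reading labels along paths defines $\sigma$ and the homomorphism.

Suppose that a geodesic of $Z$ reads a word that is not reduced.
Then it crosses distinct hyperplanes $h,h'$ with $[h]=[h']$, and all labels between them are adjacent to $[h]$.
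By $(**)$, $h'$ is not near $h$.
Let $k$ be the first hyperplane after $h$ that is not near $h$.
All hyperplanes separating $k$ from $h$ are near $h$, so $k$ is close to $h$ by $(*)$.
By $(**)$ its label is neither equal nor adjacent to $[h]$, which is a contradiction.
So $\sigma$ is isometric.

To prove (1), note that the oriented labels along a line have period $n$.
If $[h_j]$ is equal or adjacent to $[h_i]$, the claim lets us change $j$ modulo $n$ so that $|i-j|\leq r$.
Then $(**)$ gives $j=i$ in the first case and $0<|i-j|\leq R$ in the second.
The converse is clear.

To prove (2), we first observe that if distinct hyperplanes $h,k$ are not near, then $\sigma(h)$ and $\sigma(k)$ are disjoint.
If they are close, this follows from $(**)$.
Otherwise $(*)$ gives a separating hyperplane that is near neither.
By induction on distance its image is disjoint from both $\sigma(h)$ and $\sigma(k)$, and so separates them.

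Now fix a vertex $z\in P$, and let $k$ be a counterexample to (2) that is separated from $z$ by as few hyperplanes as possible.
Suppose that $h$ separates $k$ from $\hull(P)$ and is not near $k$.
Then $\sigma(h)$ separates $\sigma(k)$ from $\sigma(z)$, so it crosses $Y(P)$, contrary to minimality.
Hence $k$ is close to $\hull(P)$ by $(*)$.
Since $\sigma(k)$ crosses $Y(P)$, the label $[k]$ occurs in $\sigma(P)$.
So $k$ crosses $P$ by~(ii), which is a contradiction.
\end{proof}

\subsection{Artin Actions}

An \emph{Artin action} of $H$ is an action on a finite disjoint union $\bZ=I\times Z(\Gamma)$ that preserves the labels and orientations of edges.
Thus $h(i,z)=(hi,\rho(h,i)z)$ with $\rho(h,i)\in A$, and the same formula makes $I\times W$ an $H$-space for any $A$-space $W$.
In particular we obtain a tame $H$-system $L(\bZ)=I\times L(A)$.
We allow the edges to have any common positive rational length, and scale $L(\bZ)$ accordingly.
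A group is virtually special if and only if it has a faithful Artin action.

We may enlarge $\Gamma$ by a disjoint union.
We may also \emph{subdivide}, by composing $\rho$ with the map that raises each generator to its $c$th power and dividing the edge length by $c$.
These operations change $L(\bZ)$ only by adding lines on which no element is active, and we ignore such lines.
So any finite collection of Artin actions can be given a common graph and edge length, and we can form disjoint unions.

The \emph{oriented double} of a finite system $\Psi$ has one line for each orientation of each line of $\Psi$, and it approximates $\Psi$ with degree $2$.
Since $H$ is finitely generated, the oriented double is the system of an Artin action in which $\Gamma$ is a single vertex.

\section{Gluing Artin Actions}\label{sec:gluing}

In this section $K$ has (VRC) and acts cocompactly on a tree $T$, with finitely generated vertex stabilizers and finitely generated virtually abelian edge stabilizers.
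Stabilizers of axes are then finitely generated and virtually abelian.
Let $V$ be a set of representatives of the vertex orbits.
Fix a finite set $\cS\subseteq K$, let $\cA$ be the set of axes of its hyperbolic elements, and choose an edge $e_\alpha$ in each $\alpha\in\cA$.

Adapting a term from~\cite{Woodhouse18}, we call an Artin action $\bZ_v$ of $K_v$ \emph{fortified} if, for each edge $e$ at $v$, every $h\in K_v$ with $L(\bZ_v)_h\subseteq L(\bZ_v)_{K_e}$ has a positive power in $K_e$.
This property persists when components are added to $\bZ_v$.

\begin{prop}\label{prop:gluing}
There are finite sets $\cS_v\subseteq K_v$, for $v\in V$, with the following property.
Let $L=L^1\sqcup L^2$ be a tame $K$-system.
Let $\bZ_v=\bZ_v^1\sqcup\bZ_v^2$ be faithful fortified Artin actions such that $L(\bZ_v^i)$ approximates $L^i$ on $\cS_v$, with degree independent of $i$ and $v$.
Then there are a $K$-system $M=M^1\sqcup M^2$ and an axial $K$-system $D=D^1\sqcup D^2$ such that:
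\begin{enumerate}
\item $M^i\sqcup D^i$ approximates $L^i$ on $\cS$.
\item $M^i$ is approximated on $\cS$ by a finite system.
\item $K$ has a faithful Artin action $\bZ$ such that $L(\bZ)$ is the disjoint union of a system approximating $M$ on $\cS$, finitely many axial systems $K\times_{K_\alpha}F_\alpha$ with $\alpha\in\cA$, and lines on which no element of $\cS$ is active.
\item Suppose that $D$ has no lines associated to the axis $\alpha$ of $s\in\cS$.
If $c\in K_{e_\alpha}$ and $L_c\subseteq L_s$, then a positive power of $c$ fixes $\alpha$ pointwise.
\end{enumerate}
\end{prop}

We refer to the superscript $i$ as the \emph{colour}.
The proof occupies the rest of this section.

\subsection{Preparing the Vertex Actions}

We make four choices in turn.
\begin{itemize}
\item $T'$ is a finite subtree containing an edge from each orbit, each $e_\alpha$, and a fixed vertex of each elliptic element of $\cS$.
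\item $E'$ is a finite set containing $1$, the set $\cS$, generators of each $K_\alpha$ with $\alpha\in\cA$, and an element carrying $\alpha$ to $\alpha'$ whenever $\alpha,\alpha'\in\cA$ lie in one orbit.
\item $T''$ is a finite subtree containing $E'T'$.
\item $E''$ is a finite set containing $E'$, all $hsh^{-1}$ with $h\in E'$ and $s\in\cS$, an adapted generating set of $K_e$ for each edge $e$ of $T''$, and an element carrying $e$ to $e'$ whenever $e,e'\subseteq T''$ lie in one orbit.
\end{itemize}
Write each vertex $u$ of $T$ as $a_uv$ with $v\in V$.
Let $\cS_v$ consist of all $a_{hu}^{-1}ha_u$, where $h\in E''$ and $u,hu\in T''\cap Kv$.

Suppose that the $\bZ_v$ and approximations $\lambda_v$ are given.
Put $\bZ_u=a_u\bZ_v\subseteq K\times_{K_v}\bZ_v$ and $\lambda_u=a_u\lambda_va_u^{-1}$.
For $u\in T''$ the map $\lambda_u$ gives an approximation on $E''\cap K_u$, and
\begin{equation}\label{eq:compatible}
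\lambda_{hu}(hx)=h\lambda_u(x)
\end{equation}
whenever $h\in E''$, both $u$ and $hu$ lie in $T''$, and both sides are defined.

We may assume that $\bZ_u=I_u\times Z(\Gamma)$, with a common graph and edge length.
For an edge $e=(u,w)$ of $T''$, consider the lines of $L(\bZ_u)_{K_e}$ and $L(\bZ_w)_{K_e}$ that lie over a given line of $L_{K_e}$.
Their vertex sets map to finitely many arithmetic progressions in $\QQ$ with the same difference.
After subdividing, we may assume that these progressions coincide.

Let $\cP$ be a finite union of orbits of lines such that $L(\bZ_v)_{\cS_v}\subseteq I_v\times\cP$ for all $v$, and apply Proposition~\ref{prop:standard}.
By (VRC), choose a finite index normal subgroup $K'\leqslant K$ such that $K'\cap K_e$ acts trivially on $I_u\times A/A'$ whenever $e$ is incident to $u$.
Define
\[
\bZ_u'=K/K'\times I_u\times\big(A\times_{A'}Z(\Gamma')\big),\qquad
M_u=K/K'\times I_u\times\big(A\times_{A'}\cP\big).
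\]
Each component of the Artin action $\bZ_u'$ contains a copy of the image of $\sigma$, which we call its \emph{core}.
The cores map equivariantly and isomorphically to $1$-skeleta of components of $\bZ_u$, and $M_u$ consists of the lines of $\cP$ in all the cores.
Compose $\lambda_u$ with the projection $M_u\to L(\bZ_u)$, and keep the same name for the result.
These are approximations of a common degree $N$, and \eqref{eq:compatible} still holds.

\subsection{The Systems $M$ and $D$}

Choose one edge $e=(u,w)$ of $T''$ in each orbit.
The group $K'\cap K_e$ preserves each core, and there it commutes with all the pure factors of its elements.
So it is the stabilizer in $K_e$ of every line of $(M_u)_{K_e}$ and of $(M_w)_{K_e}$.
Lemma~\ref{lem:match} gives a $K_e$-isomorphism
\[
\varphi_e:(M_u)_{K_e}\to(M_w)_{K_e}\quad\text{with}\quad\lambda_w\varphi_e=\lambda_u.
\]
It preserves vertices and colours.
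Define $\varphi_e$ for the other edges of $T$ by equivariance.
By~\eqref{eq:compatible}, the identity $\lambda_w\varphi_e=\lambda_u$ holds for all edges of $T''$.

Let $M$ be the $K$-system obtained from $\bigsqcup_uM_u$ by making the identifications $\varphi_e$, and write $M_e$ for the common image of $(M_u)_{K_e}$ and $(M_w)_{K_e}$.
As $T$ is a tree, each $M_u$ embeds in $M$.
For each line $\ell$, the vertices $u$ and edges $e$ with $\ell\subseteq M_u$ and $\ell\subseteq M_e$ form a subtree $T_\ell$.

If $g$ fixes $u$ then $M_g=(M_u)_g$.
Indeed, suppose that $g$ is active on $\ell$ and $u\notin T_\ell$.
Then a power of $g$ fixes the edge $e$ that leaves $T_\ell$ towards $u$, and so $\ell\subseteq M_e$, which is absurd.
If $g$ has axis $\alpha$, then any subtree preserved by a power of $g$ contains $\alpha$.
So $M_g$ lies in the finite $K_\alpha$-system
\[
M_\alpha=\bigcap_{e\subseteq\alpha}M_e.
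\]

The maps $\lambda_u$ for $u\in T''$ agree wherever two of them are defined, so together they define a map $\lambda$ on part of $M$.
By our choices and~\eqref{eq:compatible}, we have $\lambda(hx)=h\lambda(x)$ whenever $h\in E'$ and $x$ lies in $M_\cS$, or in $M_\alpha$ with $\alpha\in\cA$.
For elliptic $s\in\cS$, the map $M_s\to L_s$ is $N$-to-one.
For $\alpha\in\cA$, the map $M_\alpha\to L$ is $K_\alpha$-equivariant, and it is at most $N$-to-one because $M_\alpha\subseteq M_{e_\alpha}$.

For a line $\ell$ of $L_{K_\alpha}$, let $\nu(\ell)$ be the number of lines of $M_\alpha$ over it.
Let $D_\alpha$ be the $K_\alpha$-system consisting of $N-\nu(\ell)$ copies of each such $\ell$.
Suppose that an element $c$ fixing $\alpha$ pointwise is active on $\ell$.
Then the $N$ lines of $M_{e_\alpha}$ over $\ell$ lie in $M_c\subseteq M_\alpha$, so $\nu(\ell)=N$.
Hence no elliptic element of $K_\alpha$ is active on $D_\alpha$, and $D_\alpha$ is axial.

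Let $D$ be the disjoint union of the systems $K\times_{K_\alpha}D_\alpha$, with one $\alpha\in\cA$ from each orbit.
The choice of representatives is immaterial, by the choice of $E'$.
Combine $\lambda$ with the natural equivariant map $D\to L$.
Then each line of $L_s$ has exactly $N$ preimages in $M_s\sqcup D_s$, for every $s\in\cS$.
This proves~(1).

\subsection{A Tree of Cube Complexes}

Let $Z_u$ be the product of the components of $\bZ_u'$, and let its \emph{core} be the product of their cores.
Thus $Z_u=Z(\Gamma_u)$, where $\Gamma_u$ is a join of coloured copies of $\Gamma'$, and $K_u$ acts faithfully on it.

Let $e$ be incident to $u$.
In the core of each component of $\bZ'_u$, the lines of $M_e$ span a flat preserved by $K'\cap K_e$.
That group is the stabilizer of the component in $K_e$, so the flats can be chosen equivariantly.
Let $P_{u,e}\subseteq Z_u$ be their product.
It is $K_e$-equivariantly identified with the product of the lines of $M_e$.
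Let $Y_{u,e}$ be the smallest standard subcomplex containing it, and let $\Lambda_{u,e}\subseteq\Gamma_u$ be the corresponding induced subgraph.
By Proposition~\ref{prop:standard}, the graph $\Lambda_{u,e}$ is a join of copies of $\Delta(n,R)$, one for each line of $M_e$, and
\begin{equation}\label{eq:helly}
\text{a hyperplane of $Z_u$ that crosses the core and $Y_{u,e}$ also crosses $P_{u,e}$.}
\end{equation}

For $e=(u,w)$, the map $\varphi_e$ gives a cubical isomorphism $P_{u,e}\to P_{w,e}$.
The labels along every line follow the same pattern $\Delta(n,R)$.
So this isomorphism changes labels according to a colour preserving isomorphism $\tau_e:\Lambda_{u,e}\to\Lambda_{w,e}$, which is \emph{signed} in the sense that it may invert generators.
It extends uniquely to an isomorphism $Y_{u,e}\to Y_{w,e}$ that changes labels by $\tau_e$, and by uniqueness the extension is $K_e$-equivariant.
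Use these maps to attach $Y_{u,e}\times[0,1]$ between $Z_u$ and $Z_w$.
We obtain a tree of spaces $X$ with a faithful action of $K$.
It is a CAT(0) cube complex, since the $Y_{u,e}$ are convex.

We claim that $K_e$ has finite index in the stabilizer of $Y_{u,e}$ in $K_u$.
Let $J$ be the finite index subgroup of this stabilizer that preserves each component of $\bZ_u'$.
Consider the flat $P$ in one core, and the group $B$ generated by its pure elements.
By Proposition~\ref{prop:standard}(2), the $J$-orbit of a vertex of $P$ stays in $\hull(P)$, on which $B$ is cocompact.
So a finite index subgroup of $J$ acts on each core through the corresponding $B$.
By faithfulness $J$ is finitely generated and virtually abelian.
Since $\bZ_u$ is fortified, each element of $J$ has a positive power in $K_e$, and the claim follows.

By Lemma~\ref{lem:vrc}(1) and the separability of edge groups, there is a finite index normal subgroup $K_1\leqslant K$ such that $K_1\cap K_u$ preserves the oriented labels of $Z_u$ and meets the stabilizer of each $Y_{u,e}$ inside $K_e$.
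Orient the edges of $T$ invariantly.
Suppose that distinct edges $e,e'$ in one $K_1$-orbit both start at $u$, or both end at $u$.
Then $Y_{u,e}$ and $Y_{u,e'}$ are distinct standard subcomplexes with the same labels, so they are disjoint.

\subsection{Embedding in a Right Angled Artin Group}

We now extend the $\tau_e$ to automorphisms.
The link between such extensions and special graphs of cube complexes also appears in work of Abdenbi and Wise~\cite{AW}.

The graph $\Gamma_u$ and the map $\tau_e$ depend only on the $K_1$-orbits of $u$ and $e$.
Let $\Gamma_0$ be the disjoint union of the $\Gamma_u$ over the vertices of $K_1\backslash T$.
By Hrushovski's theorem~\cite{Hrushovski}, in Herwig's form for relational structures~\cite{Herwig}, every finite coloured graph is an induced subgraph of a finite coloured graph in which all of its partial isomorphisms extend to automorphisms.
So there is a finite coloured graph $\Gamma_1\supseteq\Gamma_0$ such that each $\tau_e$ extends to a signed automorphism of $\Gamma_1$, again denoted $\tau_e$.

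Define signed automorphisms $\theta_u$ of $\Gamma_1$ by putting $\theta_o=1$ at a base vertex $o$, and $\theta_w\tau_e=\theta_u$ for each oriented edge $e=(u,w)$.
Then $\theta_{gu}=\theta_{go}\theta_u$ for $g\in K_1$.
So $g\mapsto\theta_{go}$ is a homomorphism to a finite group, and its kernel contains a finite index normal subgroup $K_2$ of $K$.
Relabel each $Z_u$ by applying $\theta_u$.
The new labels are $K_2$-invariant and agree on the two sides of each edge space.
Form $\Gamma_2$ from $\Gamma_1$ by adding, for each $K_2$-orbit of edges $e=(u,w)$, a \emph{vertical letter} $t_e$ adjacent exactly to $\theta_u\Lambda_{u,e}$.
Give the label $t_e$ to the edges of $Y_{u,e}\times[0,1]$ in the $[0,1]$ direction.

The oriented edges leaving a vertex of $X$ have distinct oriented labels, by the disjointness proved above.
Two of them span a square exactly when their labels are adjacent in $\Gamma_2$.
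This holds because $\theta_u\Gamma_u$ is an induced subgraph, each $Y_{u,e}$ is standard, and no two vertical letters are adjacent.
So the labels define a local isometry to the Salvetti complex.
It lifts to a convex embedding $X\subseteq Z(\Gamma_2)$, equivariant with respect to an injection $K_2\to A(\Gamma_2)$.
We regard $K_2$ as a subgroup of $A(\Gamma_2)$, and obtain a faithful Artin action
\[
\bZ=K\times_{K_2}Z(\Gamma_2).
\]

\subsection{The Lines of $\bZ$}

The edges of a line $\ell\subseteq M_u$ correspond to the hyperplanes along a geodesic in $Z_u$.
That geodesic reads a periodic word whose period has $n$ distinct letters and is pure.
So these are the hyperplanes of a unique line $\iota(\ell)$ of $L(A(\Gamma_2))$.
This is compatible with the identifications $\varphi_e$.
On both $\ell$ and $\iota(\ell)$, translation numbers are found by counting hyperplanes.
So $\iota$ is realised by a $K_2$-equivariant map of systems $M\to L(A(\Gamma_2))$.

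This map is injective.
Suppose that $\ell\subseteq M_u$ and $\ell'\subseteq M_w$ have the same hyperplanes.
If $u=w$, then $\ell=\ell'$ by Lemma~\ref{lem:overlap}.
Otherwise these hyperplanes cross $Y_{u,e}$, where $e$ is the first edge from $u$ towards $w$, and so they cross $P_{u,e}$ by~\eqref{eq:helly}.
Then $\ell\subseteq M_e$ by Lemma~\ref{lem:overlap}, and we finish by induction on the distance from $u$ to $w$.

Let $g\in K_2$ be a positive power of a $K$-conjugate of an element of $\cS$, or an element of an edge stabilizer.
We determine its pure factors.
If $g$ fixes $u$, then the lines of $L(\bZ_u)_g$ lie in $I_u\times\cP$, and so the pure factors of $g$ are given by $\iota(M_g)$.

Suppose that $g$ has axis $\alpha$.
The tree $T$ embeds in the tree $T_2$ dual to the vertical hyperplanes of $Z(\Gamma_2)$, so $g$ is hyperbolic on $T_2$.
Since vertical letters are pairwise non-adjacent, exactly one pure factor of $g$ involves them.
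We call it the \emph{vertical factor}; its axis is $\alpha$.
Any other pure factor $q$ is elliptic on $T_2$ and commutes with $g$.
So $q$ fixes $\alpha$ pointwise and preserves each $Y_{u,e}$ along $\alpha$.
Hence each hyperplane $k$ of the line of $q$ crosses all of these $Y_{u,e}$.

There is a $g$-invariant path in $X$ made of paths in the cores of the $Z_u$ and edges of the $P_{u,e}\times[0,1]$, with $u$ and $e$ in $\alpha$.
Since $k$ separates the two ends of this path, it crosses the core of some $Z_u$ with $u\in\alpha$.
By~\eqref{eq:helly} it crosses $P_{u,e}$ for both edges $e\subseteq\alpha$ at $u$, and therefore it crosses the neighbouring cores.
Continuing, we see that $k$ crosses $P_{u,e}$ for every $e\subseteq\alpha$.
So the line of $q$ shares infinitely many hyperplanes with some line of $\iota(M_e)$, and by Lemma~\ref{lem:overlap} it equals that line.
Thus the pure factors of $g$ are the vertical factor and those given by $\iota(M_g)$.

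Let $L_*^i\subseteq L(A(\Gamma_2))$ consist of the lines whose support lies in $\Gamma_1$ and has colour $i$.
We have shown that $K/K_2\times M^i=K\times_{K_2}M^i$ embeds in $K\times_{K_2}L^i_*$, and that the image contains all lines on which elements of $\cS$ are active.
So $K\times_{K_2}L^i_*$ approximates $M^i$ on $\cS$, with degree $[K:K_2]$.
It is approximable by Lemmas~\ref{lem:raagapprox} and~\ref{lem:induce}.
This proves~(2).

The group $K_2\cap K_\alpha$ is abelian, so all of its hyperbolic elements have the same vertical factor, and its elliptic elements have none.
Thus each $\alpha\in K\cA$ determines one line in each component of $\bZ$, and that line determines $\alpha$.
These lines form an axial $K_\alpha$-system $F_\alpha$.
Together with the previous paragraph, this proves~(3).

In the situation of (4), the lines of $M_c$ lie in $M_{e_\alpha}$ and map to $L_c\subseteq L_{K_\alpha}$.
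Since $D_\alpha$ is empty, they all lie in $M_\alpha$.
So a positive power of $s$ lying in $K_2$ preserves each of them.
It therefore commutes with all the pure factors of a power $c^r\in K_2$, and hence with $c^r$.
An elliptic element commuting with a hyperbolic one fixes its axis pointwise.
This completes the proof of Proposition~\ref{prop:gluing}.\qed

\section{Climbing the Hierarchy}\label{sec:induction}

\begin{prop}\label{prop:induction}
Let $G$ have (VRC) and let $K\leqslant G$ have an abelian hierarchy.
\begin{enumerate}
\item[(a)] Every tame $K$-system is approximable.
\item[(b)] For each finite $\cS\subseteq K$ there is a faithful Artin action $\bZ$ of $K$ such that $L(\bZ)$ approximates a finite $G$-system on $\cS$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a finite set $\cS\subseteq K$.
Call a $K$-system $Q$ \emph{absorbed} if $(W\times Q)\sqcup\Omega$ approximates $\Psi$ on $\cS$, for some nonempty finite $K$-set $W$, finite $K$-system $\Omega$ and finite $G$-system $\Psi$.
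To prove (b) it suffices to find a faithful $\bZ$ such that $L(\bZ)$ is absorbed, since we can then take two copies of $W\times\bZ$ together with the oriented double of $\Omega$.
We record three rules.

\smallskip\noindent
(R1) \emph{Rescalings and finite disjoint unions of absorbed systems are absorbed. So is any system that approximates an absorbed system on $\cS$.}
For a union, first pass to a common set $W$, and then equalize the degrees by adding copies of each $\Psi$ to the corresponding $\Omega$.
The other statements are immediate.

\smallskip\noindent
(R2) \emph{If $Q\sqcup Q'$ approximates a finite $G$-system on $\cS$, and $Q'$ is approximated on $\cS$ by a finite system, then $Q$ is absorbed.}
Take $W$ to be a trivial $K$-set whose size is the degree of the second approximation.

\smallskip\noindent
(R3) \emph{Let $\alpha$ be an axis in a $K$-tree, with $K_\alpha$ finitely generated and virtually abelian.
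If $K\times_{K_\alpha}F$ is absorbed for one axial system $F$ consisting of a single orbit of lines, then $K\times_{K_\alpha}F'$ is absorbed for every axial $F'$.}
We may assume that $F'$ is a single orbit and, after rescaling, that the slopes agree.
Choose a finite index normal subgroup $K_0\leqslant K$ such that $K_0\cap K_\alpha$ acts on each line of $F$ and $F'$ by translations.
Then $K/K_0\times(K\times_{K_\alpha}F')$ has an equivariant map of finite constant degree onto $K\times_{K_\alpha}F$.
So it is absorbed, and hence so is $K\times_{K_\alpha}F'$.

\smallskip
We now argue by induction on the depth of $K$.

\smallskip\noindent\emph{Virtually abelian groups.}
A tame system $L$ is approximated by the finite system $L_K$.
By (VRC) there is a finite $G$-system on which $K$ acts faithfully, and its oriented double proves~(b).

\smallskip\noindent\emph{Hyperbolic groups.}
By Lemma~\ref{lem:induce} we may pass to a finite index subgroup of $K$.
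So by~\cite{HW08} we may assume that $K\leqslant A(\Gamma)$ acts cocompactly on a convex subcomplex $X\subseteq Z(\Gamma)$.
Each nontrivial element of $K$ has just one pure factor, since $X$ is hyperbolic and so contains no infinite grid of hyperplanes.

Let $C\leqslant K$ be a maximal infinite cyclic subgroup, let $x$ be a letter in its support, and let $T$ be the image of $X$ in the tree $T_x$.
Then $C$ is the stabilizer of its axis in $T$.
The hypotheses of Corollary~\ref{cor:tree} hold for $T$, by Theorem~\ref{thm:shepherd}, (VRC) and Lemma~\ref{lem:overlap} respectively.
So $K\times_CF$ is approximable for every finite $C$-system $F$ with $F_C=F$.

Let $C_1,\dots,C_k$ represent the conjugacy classes of maximal cyclic subgroups containing nontrivial elements of $\cS$.
They form a malnormal collection, so $\bigsqcup_jK\times_{C_j}L_{C_j}$ approximates any tame system $L$ on $\cS$ with degree $1$.
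This proves (a).
Now take $L$ to be a finite $G$-system with every $L_{C_j}$ nonempty.
By (R2) each orbit of lines of $K\times_{C_j}L_{C_j}$ is absorbed.
The $K$-orbits of the lines of $L(A(\Gamma))_\cS$ have the form $K\times_{C_j}\ell_j$, so they are absorbed by (R3).
This proves (b).

\smallskip\noindent\emph{The inductive step.}
Let $T$ be the Bass-Serre tree of the top splitting of $K$.
We use the notation of Section~\ref{sec:gluing}, and the sets $\cS_v$ of Proposition~\ref{prop:gluing}.
By induction there are faithful Artin actions $\bZ_v$ such that $L(\bZ_v)$ approximates a finite $G$-system $\Phi_v$ on $\cS_v$, with a common even degree.
We can add any finite $G$-system to $\Phi_v$, by adding copies of its oriented double to $\bZ_v$.
So we may assume that all the $\Phi_v$ equal a single system $\Phi$.
We enlarge $\Phi$ in three further ways.

First we make each $\bZ_v$ fortified.
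Given an edge $e$ at $v$, let $J$ consist of the elements $h\in K_v$ that preserve each component of $\bZ_v$ and satisfy $L(\bZ_v)_h\subseteq L(\bZ_v)_{K_e}$.
On each component these elements act through the group generated by finitely many commuting pure elements.
So $J$ is a finitely generated abelian group, and it contains a finite index subgroup of $K_e$.
By (VRC), some finite index subgroup $G_0\leqslant G$ has a homomorphism to $\QQ^m$ that is injective on $J\cap G_0$.
Divide by the span of the image of $K_e\cap G_0$, and induce the coordinates of the quotient to finite $G$-systems.
Each element of $J$ with no positive power in $K_e$ is then active on a line on which no element of $K_e$ is active.
We add these systems to $\Phi$, for each orbit of pairs $(v,e)$.

Second, by (VRC) we arrange that $\Phi_g\neq\emptyset$ for every $g\in K_\alpha$ of infinite order, for each $\alpha\in\cA$.

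Third, let $s\in\cS$ have axis $\alpha$.
If there is a finite $G$-system $\Psi$ with $\Psi_s\not\subseteq\Psi_{K_{e_\alpha}}$, we add one such system to $\Phi$.

\smallskip
To prove (a), let $L^2$ be a tame $K$-system.
By induction it is approximated on each $\cS_v$ by a finite $K_v$-system, and hence by the system of an Artin action $\bZ_v^2$.
Equalize the degrees, and apply Proposition~\ref{prop:gluing} with $L^1=\Phi$ and $\bZ^1_v=\bZ_v$.
By part (3) the group $K$ is virtually special, so $D^2$ is approximable by Corollary~\ref{cor:axial}.
Parts (1) and (2) now show that $L^2$ is approximated on $\cS$ by a finite system.

\smallskip
To prove (b), apply Proposition~\ref{prop:gluing} with $L^1=\Phi$, and with $L^2$ and the $\bZ_v^2$ empty.
We claim that $D$ has a line associated to each $\alpha\in\cA$.
Suppose that this fails for the axis $\alpha$ of $s\in\cS$, and write $e=e_\alpha$.
By the construction of $D_\alpha$, every line of $\Phi_s$ is the image of a line of $M_\alpha\subseteq M_e$.
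So $\Phi_s\subseteq\Phi_{K_e}$.
By the third enlargement, $\Psi_s\subseteq\Psi_{K_e}$ for every finite $G$-system $\Psi$.

Let $G_0$ be the subgroup of $G$ acting on each line of $\Phi$ by translations, and let $\psi:G_0\to\QQ^m$ record the translation numbers.
Every linear functional that vanishes on $\psi(K_e\cap G_0)$ also vanishes on $\psi(\langle s\rangle\cap G_0)$, since otherwise it would induce a system $\Psi$ with $\Psi_s\not\subseteq\Psi_{K_e}$.
Hence $\psi(s^k)=\psi(c)$ for some $k\geq1$ and $c\in K_e\cap G_0$.
Then $\Phi_c=\Phi_s$, so by part (4) some positive power $c^r$ fixes $\alpha$ pointwise.
But now $s^{kr}c^{-r}$ is a hyperbolic element of $K_\alpha$ that acts trivially on $\Phi$.
This contradicts the second enlargement, and proves the claim.

By parts (1) and (2), Corollary~\ref{cor:axial} and (R2), the system $M$ and each orbit of lines of $D$ are absorbed.
By the claim and (R3), the systems $K\times_{K_\alpha}F_\alpha$ in part (3) are absorbed.
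So $L(\bZ)$ is absorbed by (R1).
\end{proof}

\begin{thm}\label{thm:main}
Suppose that $G$ has a finite index subgroup with an abelian hierarchy. The following are equivalent:
\begin{enumerate}
\item $G$ is virtually special.
\item $G$ acts properly on a locally finite CAT(0) cube complex.
\item $G$ acts properly on a finite dimensional CAT(0) cube complex.
\item $G$ is virtually RFRS.
\item $G$ has (VRC).
\end{enumerate}
\end{thm}

\begin{proof}
Assume (1).
Then $G$ acts properly on the product of the components of a faithful Artin action, which gives (2) and (3).
It is virtually RFRS by~\cite{Agol08}.
Each nontrivial element of a RFRS group has infinite order in the abelianization of a finite index subgroup containing it, so (4) implies (5); see also~\cite{MM}.

For the remaining implications we may assume that $G$ itself has an abelian hierarchy.
Proposition~\ref{prop:induction}(b), with $K=G$, shows that (5) implies (1).

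Finally assume (2) or (3), and let $L$ be the system given by Proposition~\ref{prop:cubes}.
We show by induction that every group $K$ in the hierarchy has (VRC).
This holds at depth $0$.
If the vertex groups of $K$ have (VRC), then the restriction of $L$ to each of them is approximable, by Proposition~\ref{prop:induction}(a) with that vertex group as the ambient group.
So $K$ has (VRC) by Lemma~\ref{lem:vrc}(2).
\end{proof}

The following example shows that the groups of depth $0$ cannot be arbitrary virtually compact special groups.
Like Gersten's argument in~\cite{Gersten}, it compares the lengths of conjugate elements.

\begin{exmp}
Let $H=F(x,y)\times F(a,b)$.
Let $G$ be the multiple HNN extension of $H$ in which six stable letters conjugate the first element to the second in each of the pairs
\[
(xa^{-2},x),\quad(xa^{-1},b),\quad(xb^{-1},a),\quad(ya^{-2},y),\quad(ya^{-1},b),\quad(yb,a).
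\]

Let $T_1$ and $T_2$ be the Bass-Serre trees of $\langle x\rangle*\langle y\rangle$ and $\langle a\rangle*\langle b\rangle$.
Let $a,b,x,y$ translate the square tiling of $\mathbb R^2$ by $(1,0)$, $(0,1)$, $(1,1)$ and $(1,-1)$.
The stabilizer in $H$ of a vertex of $T_1\times T_2$ is conjugate to the group generated by one of $x,y$ and one of $a,b$.
So $H$ acts freely on $T_1\times T_2\times\mathbb R^2$.
Each element in the six pairs fixes a vertex of $T_1\times T_2$ and translates the plane over that vertex.
The two translations in each pair are conjugate by a symmetry of the tiling.
Joining these planes by copies of $\mathbb R^2\times[0,1]$ gives a free action of $G$ on a $4$-dimensional CAT(0) cube complex.

Suppose that $G$ has a faithful Artin action $\bZ$.
Orient the lines of $L(\bZ)$.
For $g\in G$, let $\bar g$ be the finitely supported vector whose entry at a line of $L(\bZ)_g$ is $1/m$ times the translation number of $g^m$, for sufficiently divisible $m$.
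The map $g\mapsto\bar g$ is additive on commuting elements, and the Euclidean norm $|\bar g|$ is invariant under conjugation.
The six relations give
\begin{gather*}
\langle\bar x,\bar a\rangle=\langle\bar y,\bar a\rangle=|\bar a|^2,\qquad
\langle\bar x,\bar b\rangle=-\langle\bar y,\bar b\rangle=|\bar b|^2,\\
|\bar x|^2=|\bar y|^2=|\bar a|^2+|\bar b|^2.
\end{gather*}
Hence $|\bar x-\bar a-\bar b|^2+|\bar y-\bar a+\bar b|^2=0$, and so $2\bar a=\bar x+\bar y$.
On each component of $\bZ$, every pure factor of $a^m$ is therefore a pure factor of $x^m$ or of $y^m$, and so it commutes with $b^m$.
Thus $a^m$ and $b^m$ commute, which is false.
So $G$ is not virtually special.
\end{exmp}

\end{document}
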